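# Geodesic conjugacy rigidity of two-step nilmanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that compact two-step Riemannian nilmanifolds with topologically conjugate geodesic flows are isometric. This answers a question of Eberlein from 1994. More generally, the geodesic flow of a nilmanifold of any step determines its maximal two-step quotient. We also prove that Heisenberg manifolds with short central circles are $C^1$ conjugacy rigid among all closed Riemannian manifolds.

## 1. Introduction

All manifolds are connected and all metrics are smooth. A *$C^r$ conjugacy* between closed Riemannian manifolds is a $C^r$ diffeomorphism $F:SM\to SM'$ of unit tangent bundles with $F\circ\phi_t=\phi'_t\circ F$, where $\phi_t,\phi_t'$ are the geodesic flows. For $r=0$, $F$ is a homeomorphism.

A *nilmanifold* is a compact quotient $M=\Gamma\backslash G$, where $G$ is a simply connected nilpotent Lie group with a left-invariant metric and $\Gamma$ is a lattice. Eberlein [E] asked the following question; see also the introduction of [GM].

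> Must two-step nilmanifolds with conjugate geodesic flows be isometric?

The standard spectral invariants cannot decide this. A derivation $D$ of a Lie algebra is *almost inner* if $Dx=[x,w(x)]$ for every $x$, for some *witness* $w(x)$. Almost inner derivations that are not inner produce continuous families of non-isometric two-step nilmanifolds with the same Laplace spectrum [GW] and the same marked length spectrum [E].

### Previous results

To my knowledge, the best previous results are these.

- Eberlein [E] showed that two-step nilmanifolds with conjugate flows differ by an automorphism sending each lattice element to a conjugate of itself in $G$.
- Gordon and Mao [GM] showed that a $C^0$ conjugacy yields a continuous witness. This settles the cases where no outer derivation has one. They also proved $C^0$ rigidity for nilmanifolds of Heisenberg type, and $C^2$ rigidity for generic two-step nilmanifolds and for those "strongly in resonance".
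- Gordon, Mao and Schueth [GMS] proved rigidity for all two-step nilmanifolds when the conjugacy is symplectic.
- Fanaï [F1, F2] treated further classes. In particular, he proved $C^0$ rigidity for nilmanifolds strongly in resonance that satisfy a uniformity condition.

In all these results, both manifolds are assumed to be nilmanifolds.

### New results

For $M=\Gamma\backslash G$, let $M_2$ be the quotient of $G/[G,[G,G]]$ by the image of $\Gamma$. Give it the metric for which $M\to M_2$ is a Riemannian submersion.

**Theorem 1.** *Let $M,M'$ be nilmanifolds of any step and of dimension at least $3$, and let $F:SM\to SM'$ be a $C^0$ conjugacy. Then $M_2$ and $M'_2$ are isometric. If $M$ is two-step, there is an isometry $M\to M'$ inducing the same isomorphism of fundamental groups as $F$.*

This answers Eberlein's question, with no condition on the Lie algebra or the metric and no differentiability of $F$. In particular, non-isometric members of a two-step Gordon–Wilson family never have conjugate flows.

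**Corollary 2.** *Let $M,M'$ be closed Riemannian manifolds of dimension at least $3$ whose universal covers are nilpotent Lie groups with left-invariant metrics, one of them two-step. If their geodesic flows are $C^0$ conjugate, they are isometric.*

The next theorem assumes no homogeneity of $M'$. Suppose $\dim[G,G]=1$. Then $M$ is a circle bundle over a flat torus. Let $\ell$ be the length of the fibres, and put $\theta=\max\{|[X,Y]|:|X|=|Y|=1\}$.

**Theorem 3.** *Suppose $\dim[G,G]=1$ and $\ell\theta\le2\pi$. Let $M'$ be any closed Riemannian manifold whose geodesic flow is $C^0$ conjugate to that of $M=\Gamma\backslash G$. Then $\operatorname{vol}M'\ge\operatorname{vol}M$, with equality only if $M'$ is isometric to $M$. If the conjugacy is $C^1$, then $M'$ is isometric to $M$.*

Every Heisenberg manifold satisfies $\ell\theta\le 2\pi$ after its fibres are shrunk sufficiently. I do not know whether this hypothesis can be removed, or whether $M$ itself is determined in step three and higher.

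### The method

The strategy resembles that of Burde, Dekimpe and Verbeke [BDV, Theorem 2.2]. To show that an almost inner derivation of a free nilpotent Lie algebra is inner, they follow its witness along the lines $nx_1+x_2$. Linearity of $D$ gives a difference equation for the witness, and they isolate one homogeneous component of it.

Here the pointwise condition is not enough, even with a smooth witness. Their examples by restriction of scalars [BDV, §7] show why. In the complex Heisenberg algebra viewed over $\mathbb R$, every non-central $x$ has $\operatorname{ad}x$ onto the centre. So all eight dimensions of centre-valued derivations have witnesses that are smooth off the centre, but only four dimensions are inner.

We therefore follow the witness along the rotations traced by nearly horizontal geodesics. An energy inequality gives a differential equation for its radial part, with no derivative of $F$ taken transverse to the flow. The degree-one spherical harmonic of the solution is a constant witness.

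## 2. Setup

Let $M=\Gamma\backslash G$ have metric $g$. Put $N=G/[G,[G,G]]$, with Lie algebra $\mathfrak n$ and quotient inner product $\langle\ ,\ \rangle$. Write
$$\mathfrak z=[\mathfrak n,\mathfrak n],\qquad \mathfrak v=\mathfrak z^\perp,\qquad k=\dim\mathfrak v.$$
Identify $\mathfrak v$ with the abelianization of $G$. Let $\bar x\in\mathfrak v$ be the image of $x\in G$, let $\Lambda$ be the image of $\Gamma$, and put $T=\mathfrak v/\Lambda$.

For $\lambda\in\mathfrak z$, define a skew operator $J_\lambda$ on $\mathfrak v$ by
$$\langle J_\lambda p,q\rangle=\langle\lambda,[p,q]\rangle.$$
All velocities are left-trivialized. The geodesic equation in $N$ is $\langle\dot\xi,y\rangle=\langle\xi,[\xi,y]\rangle$ for all $y\in\mathfrak n$. For $\xi=p+\lambda\in\mathfrak v\oplus\mathfrak z$, it reads
$$\dot p=J_\lambda p,\qquad\dot\lambda=0.$$

Let $E\subset SM$ be the set of unit vectors orthogonal to the fibres of $M\to M_2$. Then $E=M\times S(\mathfrak n)$, where $S(\cdot)$ denotes the unit sphere. In the two-step case $E=SM$.

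Geodesics starting in $E$ stay in $E$ and project to geodesics of $M_2$. Hence
$$\phi_t(x,p+\lambda)=\big(x\,\sigma_{p+\lambda}(t),\ e^{tJ_\lambda}p+\lambda\big),\tag{1}$$
where $\sigma_\xi$ is the corresponding geodesic of $G$ through the identity. Right translations preserve the Haar probability measure $dx$ on $M$.

A dot will denote differentiation along the flow. A *displacement* is a continuous map
$$c=a+b:E\to\mathfrak v\oplus\mathfrak z$$
for which $\dot c$ exists and is continuous. If an orbit $\phi_te$ gives the geodesic $\sigma(t)$ in $N$, its *displaced curve* is $\sigma(t)\exp c(\phi_te)$. Since $N$ has step at most two, this curve has velocity
$$\xi+[\xi,c]+\dot c-\tfrac12[c,\dot c]
=(p+\dot a)+\big(\lambda+[p,a]+\dot b-\tfrac12[a,\dot a]\big).\tag{2}$$

For $q\in S(\mathfrak v)$, the flow preserves $M\times\{q\}$ and its measure $dx$. Therefore
$$\int_M\dot a(x,q)\,dx=0.\tag{3}$$

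The following lemma plays the role of [GM, Propositions 2.6 and 2.10].

**Lemma 4.** *Suppose $|q+\dot a(x,q)|\le1$ for all $x\in M$ and $q\in S(\mathfrak v)$. Then, for each $q\in S(\mathfrak v)$, the vector $a(x,q)$ is independent of $x$.*

*Proof.* The hypothesis says $2\langle q,\dot a\rangle+|\dot a|^2\le0$. Integrating and using (3) gives $\dot a(x,q)=0$.

The flow on $M\times\{q\}$ is right translation by a one-parameter subgroup. By Green's theorem [AGH], such a flow is ergodic whenever the induced linear flow on $T$ is ergodic. This holds for a dense set of $q$. For these $q$, the continuous invariant function $a(\cdot,q)$ is constant. Continuity gives the conclusion for all $q$. ∎

## 3. A comparison principle

Let $g'$ be a second inner product on $\mathfrak n$, with norm $|\cdot|'$. The $g'$-orthogonal complement of $\mathfrak z$ is the graph
$$\{p+Dp:p\in\mathfrak v\}$$
of a linear map $D:\mathfrak v\to\mathfrak z$. Extended by zero on $\mathfrak z$, the map $D$ is a derivation. The two quotient norms on $\mathfrak n/\mathfrak z\cong\mathfrak v$ are $|p|$ and $|p+Dp|'$.

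**Proposition 5.** *Suppose there is a displacement all of whose displaced curves have $g'$-speed at most $1$. Then:*

(a) *$|p+Dp|'\le|p|$ for all $p\in\mathfrak v$.*

*If equality holds in* (a) *for all $p$, then also:*

(b) *there is $w\in\mathfrak v$ with $Dp=[p,w]$ for all $p\in\mathfrak v$;*

(c) *$|z|'\le|z|$ for all $z\in\mathfrak z$.*

### Proof of (a)

Let $q\in S(\mathfrak v)$. By (2), each vector $q+\dot a(x,q)$ has $g'$-quotient norm at most $1$. By (3), the mean of these vectors is $q$. Convexity of the norm gives (a).

From now on, assume equality in (a).

### The energy inequality

Write the velocity (2) as $p'+Dp'+\lambda'$, with $p'\in\mathfrak v$ and $\lambda'\in\mathfrak z$. Then
$$p'=p+\dot a,\qquad |p'|^2+(|\lambda'|')^2\le1,$$
and
$$\dot b-D\dot a=\lambda'-\lambda+Dp-[p,a]+\tfrac12[a,\dot a].$$

Define a continuous function on $E$ by
$$u=\langle a,p\rangle+\langle b-Da,\lambda\rangle.$$
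In $\dot u$, the terms $\langle a,J_\lambda p\rangle$ and $-\langle[p,a],\lambda\rangle$ cancel. Since $|p|^2+|\lambda|^2=1$, we obtain
$$\dot u=\langle p,p'\rangle+\langle\lambda,\lambda'\rangle-1
+\langle\lambda,Dp\rangle+\tfrac12\langle J_\lambda a,\dot a\rangle.$$

Put
$$\|\lambda\|_*=\max\{\langle\lambda,z\rangle:z\in\mathfrak z,\ |z|'\le1\},\qquad
\Delta(\lambda)=\|\lambda\|_*^2-|\lambda|^2.$$
Then $\Delta$ is a quadratic form on $\mathfrak z$. We have
$$2\langle p,p'\rangle=|p|^2+|p'|^2-|\dot a|^2,\qquad
2\langle\lambda,\lambda'\rangle\le\|\lambda\|_*^2+(|\lambda'|')^2.$$
Substituting gives
$$\dot u\le\langle\lambda,Dp\rangle+\tfrac12\Delta(\lambda)
-\tfrac12\big(|\dot a|^2-\langle J_\lambda a,\dot a\rangle\big).\tag{4}$$

### Proof of (b)

Completing the square gives $|\dot a|^2-\langle J_\lambda a,\dot a\rangle\ge-\frac14|J_\lambda a|^2$. Since $a$ is bounded, (4) yields a constant $C$ such that
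$$\dot u\le\langle\lambda,Dp\rangle+C|\lambda|^2\qquad\text{on }E.$$

Let $U(\xi)=\int_Mu(x,\xi)\,dx$. This is a continuous function on $S(\mathfrak n)$. Integrate the last inequality in time and over $M$. By (1) and the invariance of $dx$, for $t\ge0$,
$$U(e^{tJ_\lambda}p+\lambda)-U(p+\lambda)
\le\int_0^t\langle\lambda,De^{\tau J_\lambda}p\rangle\,d\tau+Ct|\lambda|^2.\tag{5}$$

Fix $q\in S(\mathfrak v)$, $\mu\in\mathfrak z$ and $s\ge0$. For small $\varepsilon>0$, apply (5) with $t=s/\varepsilon$ to the unit vector
$$\xi_\varepsilon=\sqrt{1-\varepsilon^2|\mu|^2}\;q+\varepsilon\mu.\tag{6}$$
The error term is $Cs\varepsilon|\mu|^2$. Write $f=U|_{S(\mathfrak v)}$ and let $\varepsilon\to0$. Continuity of $U$ gives
$$f(e^{sJ_\mu}q)-f(q)\le\int_0^s\langle\mu,De^{\tau J_\mu}q\rangle\,d\tau.$$
Replacing $(q,\mu)$ by $(e^{sJ_\mu}q,-\mu)$ changes the sign of both sides. Hence equality holds:
$$f(e^{sJ_\mu}q)-f(q)=\int_0^s\langle\mu,De^{\tau J_\mu}q\rangle\,d\tau.\tag{7}$$

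Let $dq$ be the rotation-invariant probability measure on $S(\mathfrak v)$, so that $k\int\langle y,q\rangle q\,dq=y$ for $y\in\mathfrak v$. Define
$$w=k\int_{S(\mathfrak v)}f(q)\,q\,dq.$$
This vector does not depend on $\mu$. Multiply (7) by $kq$ and integrate over the sphere. Since $e^{sJ_\mu}$ is orthogonal,
$$e^{-sJ_\mu}w-w=\int_0^se^{-\tau J_\mu}D^{\mathsf T}\mu\,d\tau.$$
Differentiating at $s=0$ gives $D^{\mathsf T}\mu=-J_\mu w$. Thus, for all $\mu$ and $p$,
$$\langle\mu,Dp\rangle=-\langle J_\mu w,p\rangle=\langle\mu,[p,w]\rangle.$$
This proves (b).

### Proof of (c)

By duality of norms, it suffices to prove $\Delta(\mu)\ge0$ for all $\mu\ne0$. Since $\mathfrak z=[\mathfrak v,\mathfrak v]$, the operator $J=J_\mu$ is nonzero. Rescale $\mu$ so that $J$ has operator norm $1$, and choose a unit vector $q$ with $J^2q=-q$.

For a $C^1$ curve $\alpha:[0,2\pi]\to\mathfrak v$, put
$$Q(\alpha)=\int_0^{2\pi}\big(|\partial_s\alpha|^2-\langle J\alpha,\partial_s\alpha\rangle\big)\,ds.$$
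We claim that
$$Q(\alpha)\ge-9\,|\alpha(2\pi)-\alpha(0)|\,\sup|\alpha|.\tag{8}$$

If $\beta$ is a closed curve with mean $m$, Wirtinger's inequality gives
$$\int\langle J\beta,\partial_s\beta\rangle=\int\langle J(\beta-m),\partial_s\beta\rangle\le\int|\partial_s\beta|^2,$$
so $Q(\beta)\ge0$. In general, write $\alpha(s)=\beta(s)+sr$, where $2\pi r=\alpha(2\pi)-\alpha(0)$ and $\beta$ is closed. Expanding and integrating by parts,
$$Q(\alpha)=Q(\beta)+2\pi|r|^2+2\int_0^{2\pi}\langle Jr,\beta\rangle\,ds-2\pi\langle Jr,\beta(2\pi)\rangle.$$
This is at least $-6\pi|r|\sup|\beta|$. Since $\sup|\beta|\le3\sup|\alpha|$, claim (8) follows.

Now take $\xi_\varepsilon$ as in (6). Along the orbit of $(x,\xi_\varepsilon)$, the vector $p(t)$ has period $2\pi/\varepsilon$ and mean zero. Integrate (4) over this period and over $x\in M$. The left side contributes $U(\xi_\varepsilon)-U(\xi_\varepsilon)=0$, and the term $\langle\lambda,Dp\rangle$ also contributes zero. Dividing by $\varepsilon/2$ gives
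$$2\pi\Delta(\mu)\ge\int_MQ(\alpha_{x,\varepsilon})\,dx,\qquad
\alpha_{x,\varepsilon}(s)=a\big(\phi_{s/\varepsilon}(x,\xi_\varepsilon)\big).$$

The curves $\alpha_{x,\varepsilon}$ are uniformly bounded, and both endpoints of each are values of $a(\cdot,\xi_\varepsilon)$. Lemma 4 applies because $|p'|\le1$. By that lemma and uniform continuity, $a(\cdot,\xi_\varepsilon)$ converges uniformly to a constant as $\varepsilon\to0$. So (8) gives $\Delta(\mu)\ge0$. ∎

## 4. Proofs of Theorem 1 and Corollary 2

Let $F:SM\to SM'$ be a conjugacy between closed Riemannian manifolds, with $\dim M\ge3$. The dimensions agree, and the sphere fibres are simply connected. So $F$ identifies the two fundamental groups and lifts to an equivariant homeomorphism
$$\widetilde F:S\widetilde M\to S\widetilde M'.$$
By uniqueness of path lifting, $\widetilde F$ commutes with the geodesic flows. Let $P(e)\in\widetilde M'$ be the footpoint of $\widetilde F(e)$.

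### Proof of Theorem 1

By Malcev's theorem [R, Chapter II], an isomorphism between lattices in simply connected nilpotent Lie groups extends uniquely to an isomorphism of the groups. We may therefore assume that $M$ and $M'$ are the same quotient $\Gamma\backslash G$, with left-invariant metrics $g$ and $g'$, and that $\widetilde F$ commutes with $\Gamma$. We also write $g'$ for the induced inner product on $\mathfrak n$.

For $x\in G$ and $\xi\in S(\mathfrak n)$, define $c(x,\xi)\in\mathfrak n$ by
$$\exp c(x,\xi)=\text{the image in $N$ of }x^{-1}P(x,\xi).\tag{9}$$
The map $c$ is continuous and $\Gamma$-invariant, so it descends to $E$. Its derivative along the flow exists and is a smooth function of $(x,\xi)$ and $\widetilde F(x,\xi)$. Hence $c$ is a displacement.

The displaced curves are projections to $N$ of unit-speed $g'$-geodesics, so their $g'$-speed is at most $1$. Thus Proposition 5 applies. Using $F^{-1}$, it also applies with $g$ and $g'$ exchanged.

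Part (a), in both directions, shows that the quotient norms on $\mathfrak n/\mathfrak z$ agree. Part (c), in both directions, then shows that the norms on $\mathfrak z$ agree. Consequently
$$p+\lambda\longmapsto p+Dp+\lambda$$
is a linear isometry $(\mathfrak n,g)\to(\mathfrak n,g')$.

By part (b), this map is $\xi\mapsto\xi+[\xi,w]$. That is the left-trivialized differential of the right translation $x\mapsto x\exp w$. This translation is therefore an isometry $(N,g)\to(N,g')$. It commutes with $\Gamma$, so it descends to an isometry $M_2\to M_2'$.

If $M$ is two-step, then $G=N$, and equivariance gives the assertion about fundamental groups. ∎

### Proof of Corollary 2

Let $N,N'$ be the universal covers, with $N$ two-step, and let $\Pi$ be the common fundamental group. The isometry group of $N$ is $N\rtimes K$, where $K$ is its compact group of orthogonal automorphisms [W]. A discrete cocompact subgroup of $N\rtimes K$ meets $N$ in a lattice, which has finite index in that subgroup [A]. The same statements hold for $N'$.

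So the elements of $\Pi$ acting by left translations on both covers form a normal subgroup $\Gamma$ of finite index. By the preceding proof, the set $\mathcal I$ of $\Gamma$-equivariant isometries $N\to N'$ is nonempty.

Two elements of $\mathcal I$ differ by an isometry $x\mapsto n\kappa(x)$ of $N$ commuting with $\Gamma$, where $n\in N$ and $\kappa\in K$. Then $\kappa$ is conjugation by $n^{-1}$ on $\Gamma$, and hence on $N$. Being unipotent and orthogonal, $\kappa$ is trivial, and $n$ is central. Thus $\mathcal I$ is an affine space over the vector group $Z(N)$.

The finite group $\Pi/\Gamma$ acts affinely on $\mathcal I$ by $\Psi\mapsto\gamma\Psi\gamma^{-1}$. The barycentre of an orbit is a fixed point, that is, a $\Pi$-equivariant isometry. ∎

## 5. Proof of Theorem 3

Here $G=N$, $k\ge2$, and $\mathfrak z=\mathbb RZ$ with $|Z|=1$. The operator norm of $J_Z$ is $\theta$. The kernel of $\Gamma\to\Lambda$ is generated by the central element $\gamma_0=\exp(\ell Z)$, and $\operatorname{vol}M=\ell\operatorname{vol}T$. Identify $\pi_1M'$ with $\Gamma$ as in §4.

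Steps 2 and 3 adapt the systolic argument of Ivanov and Katz [IK] and the analysis of its equality case by Bangert, Croke, Ivanov and Katz [BCIK].

### Step 1. Lengths of loops

For $\gamma\ne1$, the least length of a loop in the class of $\gamma$ is the least $L>0$ such that $\phi_Le=\gamma e$ for some unit vector $e$ on the universal cover. This number is therefore the same for $M$ and $M'$. We claim that, for $x\in\widetilde M'$,
$$d'(x,\gamma x)\ge|\bar\gamma|\quad(\gamma\in\Gamma),\qquad
d'(x,\gamma_0^mx)\ge\ell\quad(m\in\mathbb Z\setminus\{0\}).\tag{10}$$

It suffices to check these bounds in $N$. The first holds because $N\to\mathfrak v$ is $1$-Lipschitz.

For the second, consider a geodesic with initial unit velocity $p+\lambda$ that is translated by $\gamma_0^m$ in time $L>0$. If $p=0$, then $L=|m|\ell$. Otherwise $\int_0^Le^{tJ_\lambda}p\,dt=0$ with $p\ne0$. So $J_\lambda$ has an eigenvalue $i\omega$ with $\omega L\in2\pi\mathbb Z\setminus\{0\}$. Since $|\omega|\le\theta$, we get $L\ge2\pi/\theta\ge\ell$.

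### Step 2. The volume inequality

Call $A:\widetilde M'\to\mathfrak v$ *equivariant* if $A(\gamma x)=A(x)+\bar\gamma$. Such a map descends to $\bar A:M'\to T$. For Lipschitz equivariant $A$, put
$$\mathcal E(A)=\int_{M'}\big(|dA|^2/k\big)^{k/2},$$
where $|dA|$ is the Hilbert–Schmidt norm.

First let $A$ be smooth. The space
$$\Gamma\backslash\{(x,n)\in\widetilde M'\times N:\bar n=A(x)\}$$
is a principal $\mathbb R$-bundle over $M'$, so it has a smooth section. This gives a $\Gamma$-equivariant map
$$\tilde h:\widetilde M'\to N,\qquad\tilde h(x)=\exp\big(A(x)+\zeta(x)Z\big),\tag{11}$$
which descends to a map $h:M'\to M$ covering $\bar A$.

The map $x\mapsto\tilde h(P(x,Z))$ is an equivariant self-map of the contractible space $N$. It therefore induces a self-map of $M$ homotopic to the identity. This self-map factors through $h$, so $h$ has degree $1$ modulo $2$.

Let $y$ be a regular value of $\bar A$. Restrict $h$ to a map from $\bar A^{-1}(y)$ to the circle of $M$ above $y$. A regular value of this restriction is a regular value of $h$, with the same preimages. Hence some component of $\bar A^{-1}(y)$ maps to that circle with odd degree. This component represents a nonzero power of $\gamma_0$, so by (10) it has length at least $\ell$.

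The arithmetic–geometric mean inequality and the coarea formula now give
$$\mathcal E(A)\ge\int_{M'}\operatorname{Jac}A
=\int_T\operatorname{length}\bar A^{-1}(y)\,dy\ge\ell\operatorname{vol}T=\operatorname{vol}M.\tag{12}$$
A Lipschitz equivariant map differs from a smooth one by a Lipschitz map $M'\to\mathfrak v$. Approximating the latter in $W^{1,k}$ extends the bound $\mathcal E(A)\ge\operatorname{vol}M$ to all Lipschitz equivariant maps.

Fix $o\in\widetilde M'$ and orthonormal coordinates on $\mathfrak v$. Define
$$A_i(x)=\inf_{\gamma\in\Gamma}\big(\bar\gamma_i+d'(\gamma o,x)\big),\qquad i=1,\dots,k.$$
These functions are finite by (10), and they are $1$-Lipschitz. The map $A=(A_1,\dots,A_k)$ is equivariant, and $|dA|^2\le k$ almost everywhere. Thus
$$\operatorname{vol}M'\ge\mathcal E(A)\ge\operatorname{vol}M.$$

### Step 3. Equality gives a circle bundle

Assume from now on that the volumes are equal. Then $|dA|^2=k$ almost everywhere, and $A$ minimizes $\mathcal E$. The first variation gives $\int\langle dA,d\chi\rangle=0$ for every smooth $\chi:M'\to\mathfrak v$. So $A$ is harmonic, and hence smooth.

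Equality holds throughout (12). All $k$ singular values of $dA$ therefore equal $1$, so $\bar A$ is a Riemannian submersion. The fibre length is continuous, is at least $\ell$, and has mean $\ell$. By Step 2, each fibre is thus a single circle of length $\ell$. It is shortest in its free homotopy class, so it is a geodesic.

By the homotopy sequence of $\bar A$, each fibre generates $\langle\gamma_0\rangle$. Orient the fibres to represent $\gamma_0$, and let $V$ be their unit tangent field.

The field $V$ is Killing. Indeed, $\mathcal L_Vg'$ vanishes on pairs of horizontal vectors because $\bar A$ is a Riemannian submersion. It vanishes on pairs containing $V$ because $|V|=1$ and $\nabla_VV=0$. The lifted flow $\psi_t$ of $V$ commutes with $\Gamma$, preserves $A$, and satisfies $\psi_\ell=\gamma_0$.

Construct (11) for this $A$. Equivariance says that $\zeta(\gamma x)-\zeta(x)$ is a prescribed function of $\gamma$ and $A(x)$. It is therefore preserved when we replace $\zeta$ by
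$$\frac1\ell\int_0^\ell\big(\zeta(\psi_tx)-t\big)\,dt.$$
The integrand is $\ell$-periodic in $t$, so the new map satisfies $\tilde h(\psi_tx)=\tilde h(x)\exp(tZ)$. Hence $h$ is an isomorphism of principal circle bundles over $T$.

Identify $M'$ with $M$ through $h$. Then $Z$ is a unit Killing field for $g'$, and there is a smooth $1$-form $\eta$ on $T$ with the following property. Above $y\in T$, the $g'$-orthogonal complement of $Z$ consists of the vectors
$$p+\eta_y(p)Z\qquad(p\in\mathfrak v),$$
and such a vector has length $|p|$.

### Step 4. The form $\eta$ is closed

Define the displacement $c=a+b$ by (9). Its displaced curves have $g'$-speed $1$. By (2), $|q+\dot a(x,q)|\le1$ for $q\in S(\mathfrak v)$. Lemma 4 gives $a(x,q)=a(q)$.

The displaced curve of the orbit of $(x,q)$ thus has velocity $q+[q,a(q)]+\dot b$. Its projection to $T$ already has speed $1$, so this velocity is $g'$-orthogonal to $Z$. Writing $y\in T$ for the image of $x$, we get
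$$[q,a(q)]+\dot b(x,q)=\eta_{y+a(q)}(q)\,Z.\tag{13}$$

Let $\nu\ne0$ belong to the dual lattice of $\Lambda$, and take any unit $q\perp\nu$. The function $e^{-2\pi i\langle\nu,y\rangle}$ has mean zero and is invariant under the flow on $M\times\{q\}$. Multiply (13) by it and integrate over $M$. Both terms on the left contribute zero. Hence the Fourier coefficient of $\eta$ satisfies
$$\widehat\eta(\nu)(q)=0\qquad\text{for all }q\perp\nu.$$
So $\widehat\eta(\nu)$ is a multiple of $\langle\nu,\cdot\rangle$ for each $\nu\ne0$, which means $d\eta=0$.

Write $\eta=\eta_0+d\rho$, with $\eta_0$ constant and $\rho\in C^\infty(T)$. The diffeomorphism $x\mapsto x\exp(-\rho(y)Z)$ preserves $Z$ and sends $p+\eta_y(p)Z$ to $p+\eta_0(p)Z$. It therefore carries $g'$ to a left-invariant metric. By Theorem 1, $M'$ is isometric to $M$.

Finally, Croke and Kleiner [CK] proved that closed Riemannian manifolds with $C^1$ conjugate geodesic flows have equal volume. This gives the last assertion of Theorem 3. ∎

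## References

[A] L. Auslander, *Bieberbach's theorems on space groups and discrete uniform subgroups of Lie groups*, Ann. of Math. 71 (1960), 579–590.

[AGH] L. Auslander, L. Green, F. Hahn, *Flows on Homogeneous Spaces*, Ann. of Math. Studies 53, Princeton, 1963.

[BCIK] V. Bangert, C. Croke, S. Ivanov, M. Katz, *Boundary case of equality in optimal Loewner-type inequalities*, Trans. Amer. Math. Soc. 359 (2007), 1–17; arXiv:math/0406008.

[BDV] D. Burde, K. Dekimpe, B. Verbeke, *Almost inner derivations of Lie algebras II*, arXiv preprint, May 2019.

[CK] C. Croke, B. Kleiner, *Conjugacy and rigidity for manifolds with a parallel vector field*, J. Differential Geom. 39 (1994), 659–680.

[E] P. Eberlein, *Geometry of 2-step nilpotent groups with a left invariant metric*, Ann. Sci. École Norm. Sup. 27 (1994), 611–660.

[F1] H.-R. Fanaï, *Rigidité du flot géodésique de certaines nilvariétés de rang deux*, Sémin. Théor. Spectr. Géom. 15 (1996–97), 25–36.

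[F2] H.-R. Fanaï, *Conjugaison géodésique des nilvariétés de rang deux*, J. Lie Theory 10 (2000), 147–155.

[GM] C. Gordon, Y. Mao, *Geodesic conjugacy in two-step nilmanifolds*, arXiv:math/9503220.

[GMS] C. Gordon, Y. Mao, D. Schueth, *Symplectic rigidity of geodesic flows on two-step nilmanifolds*, Ann. Sci. École Norm. Sup. 30 (1997), 417–427.

[GW] C. Gordon, E. Wilson, *Isospectral deformations of compact solvmanifolds*, J. Differential Geom. 19 (1984), 241–256.

[IK] S. Ivanov, M. Katz, *Generalized degree and optimal Loewner-type inequalities*, Israel J. Math. 141 (2004), 221–233.

[R] M. S. Raghunathan, *Discrete Subgroups of Lie Groups*, Springer, 1972.

[W] E. Wilson, *Isometry groups on homogeneous nilmanifolds*, Geom. Dedicata 12 (1982), 337–346.
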